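\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\U}{\mathcal U}
\newcommand{\bC}{\mathbf C}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bxi}{\boldsymbol \xi}

\title[Transcendence beyond Hadamard gaps]{Transcendence beyond Hadamard gaps:\\ power series supported on $S$-units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a finite set of primes. We consider power series with finitely many distinct algebraic coefficients, whose exponents have all their prime factors in $S$. We show that such a series, unless it is a polynomial, takes a transcendental value at every non-zero algebraic point of the open unit disc. This applies to $\sum z^{2^a3^b}$, which has no Hadamard gaps and satisfies no linear Mahler equation. The result is deduced from a general theorem of algebraic independence, valid over the complex and the $p$-adic numbers. As an application, we determine the algebraic relations between the values of the generating series of smooth numbers at multiplicatively dependent points.
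\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A power series $\sum a_kz^{n_k}$ with large gaps is expected to take transcendental values at algebraic points. Liouville's inequality confirms this when the ratios $n_{k+1}/n_k$ are unbounded (see \cite{Ma65}). When they are bounded, three approaches have been successful, and each comes with its own restriction.

\begin{itemize}
\item[(A)] Mahler's method \cite{Ma29} works at all algebraic points, but it requires a functional equation.

\item[(B)] The Subspace Theorem, as used by Corvaja and Zannier \cite{CZ}, also works at all algebraic points, but it requires Hadamard gaps, that is, $\liminf n_{k+1}/n_k>1$.

\item[(C)] The digit counting method of Bailey, Borwein, Crandall, and Pomerance \cite{BBCP} allows much smaller gaps. Even in the extended form due to Kaneko \cite{Ka16}, it requires the point to be the reciprocal of a Pisot or Salem number.
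\end{itemize}

Given a finite non-empty set $S$ of primes, let $\U_S$ be the set of positive integers all of whose prime factors belong to $S$, and put
$$
F_S(z):=\sum_{n\in\U_S}z^n\,.
$$
When $S$ consists of one prime, this is the series with which Mahler's method began. As soon as $S$ contains two primes, both (A) and (B) break down. To our knowledge, it was not known whether the number
$$
F_{\{2,3\}}(2/3)=\sum_{a,b\geq0}(2/3)^{2^a3^b}
$$
is irrational. The aim of this paper is to settle the question of transcendence for all these series, and for all their subseries, at all algebraic points.

Throughout, $\bC$ is either $\mathbb C$ or one of the fields $\mathbb C_p$, and $\Qb$ is the algebraic closure of $\mathbb Q$ in $\bC$. An \emph{$S$-series} is a power series $\sum_{n\in\U_S}a_nz^n$ whose coefficients belong to a finite subset of $\Qb$. These coefficients are allowed to vanish.

\begin{thm}[Transcendence]\label{thm:trans}
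Let $f(z)$ be an $S$-series that is not a polynomial. Then $f(\alpha)$ is transcendental for every $\alpha\in\Qb$ with $0<|\alpha|<1$.
\end{thm}

We obtain it from the following result.

\begin{thm}[Algebraic independence]\label{thm:main}
Let $f_1(z),\ldots,f_m(z)$ be $S$-series and let $\eta>0$. Assume that each non-trivial $\Qb$-linear combination of these series has at least $(\log X)^{\eta}$ non-zero coefficients of index at most $X$, for all large $X$. Then $f_1(\alpha),\ldots,f_m(\alpha)$ are algebraically independent over $\Qb$ for every $\alpha\in\Qb$ with $0<|\alpha|<1$.
\end{thm}

\begin{rem}
The series must of course be linearly independent modulo polynomials. We do not know whether this weaker assumption suffices when $m\geq 2$. The two assumptions are equivalent in all the examples of Section~\ref{sec:app}.
\end{rem}

For the series $F_S$ themselves, Theorem~\ref{thm:main} has the following consequence.

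\begin{thm}\label{thm:smooth}
The following properties hold.
\begin{itemize}
\item[{\rm (i)}] Let $\alpha\in\Qb$ with $0<|\alpha|<1$. The numbers $F_S(\alpha)$, where $S$ runs over all finite non-empty sets of primes, are algebraically independent over $\Qb$.
\item[{\rm (ii)}] Let $S_1,\ldots,S_m$ be finite non-empty sets of primes, and let $\alpha_1,\ldots,\alpha_m\in\Qb$ be pairwise multiplicatively dependent, with $0<|\alpha_i|<1$. The ideal of algebraic relations over $\Qb$ between $F_{S_1}(\alpha_1),\ldots,F_{S_m}(\alpha_m)$ is generated by polynomials of degree one.
\end{itemize}
\end{thm}

Let us describe the proof. The point $\alpha$ need not be close to $0$, but we can replace it with $\alpha^j$ by sorting the exponents modulo $j$. Each $f_i(\alpha)$ then becomes a linear form, with coefficients of height $O(j)$, in the values at $\alpha^j$ of at most $r$ new series. The moduli $j$ can be chosen so that $r=j^{o(1)}$. We are thus evaluating few series, with small coefficients, at a very small point.

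This is the situation of Siegel's method for $G$-functions \cite{Si,Bo}, from which we borrow the use of monomials of large degree. Here there is no differential equation to provide a zero estimate. We get one from Evertse's theorem on $S$-unit equations, and it is doubly exponential in a power of $r$. Two facts make such a weak bound sufficient. First, a covering argument removes the need for the orders of vanishing to be nearly consecutive. Second, our series are so sparse that only the double logarithm of the order of truncation enters the estimates.

Section~\ref{sec:gap} places the problem among earlier results. Section~\ref{sec:crit} establishes a general inequality for values of power series at a small point. The decomposition into residue classes and the zero estimate are the subject of Section~\ref{sec:split}. Theorems~\ref{thm:trans} and~\ref{thm:main} are proved in Section~\ref{sec:proof}, and Section~\ref{sec:app} contains the proof of Theorem~\ref{thm:smooth} and two further applications.

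\section{Gap series and their values}\label{sec:gap}

In this section, we explain why the series
$$
F(z):=F_{\{2,3\}}(z)=z+z^2+z^3+z^4+z^6+z^8+z^9+z^{12}+\cdots
$$
lies outside the scope of earlier work. Nothing here is used in the proofs.

\subsection{Functional equations and Hadamard gaps}
Mahler \cite{Ma29} proved that the values of $\sum z^{d^k}$, $d\geq2$, at non-zero algebraic points of the open unit disc are transcendental. Nishioka \cite{Ni} proved that their values at one such point are algebraically independent as $d$ varies. Her proof relies on $S$-unit equations, as ours does. Adamczewski and Faverjon \cite{AF} have since treated arbitrary Mahler functions in several bases and at several points. In another direction, Corvaja and Zannier \cite[Corollary 5]{CZ} proved transcendence for all series with Hadamard gaps and with algebraic coefficients of small height.

The ratio of two consecutive exponents of $F$ tends to $1$, and their difference tends to infinity. Hence $F$ has no Hadamard gaps and, by Cobham's gap theorem \cite{Co}, its coefficients do not form an automatic sequence. It follows from \cite{ABS} that $F$ is not a Mahler function. We do have
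$$
F(z)-F(z^2)=\sum_{b\geq0}z^{3^b}\,,
$$
but each iteration of this identity brings in a new transcendental number.

\subsection{Pisot and Salem numbers}
Let $\beta$ be a Pisot or Salem number, and let $(t_n)$ be a bounded sequence of non-negative integers with infinitely many non-zero terms. If $\sum t_n\beta^{-n}$ is algebraic, the number of $n\leq X$ with $t_n\neq0$ grows at least like a power of $X$. This is proved in \cite{BBCP} for binary expansions and in \cite{Ka16} in general. In particular, $F(1/\beta)$ is transcendental. For algebraic independence of non-lacunary series, see \cite{Ka17}, where the difficulty of this case is emphasized, and the recent work \cite{KOT}.

The method depends on the positivity of the coefficients. It also depends on the fact that $1/\beta$ has absolute value less than $1$ at a single place. At the point $2/3$ the series converges both in $\mathbb R$ and in $\mathbb Q_2$, and an assumption on the real sum gives no information on the $2$-adic one. The following question thus remained unanswered.

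\begin{prob}\label{prob}
Let $S$ contain at least two primes. Is $F_S(\alpha)$ transcendental for every algebraic number $\alpha$ with $0<|\alpha|<1$?
\end{prob}

Theorem~\ref{thm:trans} shows that the answer is yes.

\section{Values of power series at a small point}\label{sec:crit}

The goal of this section is Proposition~\ref{prop:crit}. We begin with two lemmas.

\subsection{Heights of subspaces}
Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual absolute value of $\mathbb Q_v$, and put $\delta_v:=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Our vector spaces come with a distinguished basis, which is the basis of monomials for spaces of polynomials. It induces bases of duals, tensor products and exterior powers. We let $\Vert\cdot\Vert_v$ be the Euclidean norm in this basis if $v$ is archimedean, and the maximum norm otherwise.

The height of a non-zero vector is $h(x):=\sum_v\delta_v\log\Vert x\Vert_v$. It is non-negative by the product formula. The height $h(E)$ of a subspace is that of the exterior product of a basis, with $h(\{0\})=0$. For an algebraic number, $h$ is the absolute logarithmic Weil height. We use the following standard facts (see \cite[Section 2.8]{BG}):
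\begin{itemize}
\item $\Vert x\wedge y\Vert_v\leq\Vert x\Vert_v\Vert y\Vert_v$ when $x$ and $y$ are exterior products of vectors;
\item a subspace $E$ and its annihilator $E^\perp$ have the same height;
\item the direct sum of $n$ copies of $E$ has height $n\,h(E)$.
\end{itemize}
For a linear map $\sigma$ with operator norms $\Vert\sigma\Vert_v$, we put
$$
h^+(\sigma):=\sum_v\delta_v\log\max(1,\Vert\sigma\Vert_v)\,.
$$
This quantity is unchanged by transposition.

\begin{lem}\label{lem:image}
For every subspace $E$ of the source of $\sigma$, we have
$$
h(\sigma(E))\leq h(E)+h^+(\sigma)\dim E\,.
$$
\end{lem}

\begin{proof}
Let $x$ be the exterior product of a basis of $E_0:=E\cap\ker\sigma$, and complete this basis to a basis of $E$ by vectors $y_1,\ldots,y_d$. At a place $v$, let $y_i'$ be the projection of $y_i$, along $E_0\otimes K_v$, on an orthogonal complement of this space. Such a complement also exists when $v$ is finite, because a saturated sublattice is a direct summand. Since $\sigma y_i=\sigma y_i'$, we get
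\begin{align*}
\Vert x\Vert_v\,\Vert\sigma y_1\wedge\cdots\wedge\sigma y_d\Vert_v
&\leq\Vert\sigma\Vert_v^d\,\Vert x\Vert_v\,\Vert y'_1\wedge\cdots\wedge y'_d\Vert_v\\
&=\Vert\sigma\Vert_v^d\,\Vert x\wedge y_1\wedge\cdots\wedge y_d\Vert_v\,.
\end{align*}
We conclude by summing the logarithms with weights $\delta_v$ and using $h(E_0)\geq0$.
\end{proof}

\subsection{A covering lemma}
The next lemma is a finite form of a theorem of Lorentz \cite{Lo} on additive complements. We give the usual probabilistic proof. Intervals are intervals of integers.

\begin{lem}\label{lem:cover}
Let $\mathcal O\subset[0,\Phi)$ be a set of $\nu$ integers containing $0$, and put $T:=\nu\Phi$. There is a set $G\subset[0,T)$ with at most $(2+\log\nu)\Phi$ elements such that $[0,T)\subset\mathcal O+G$.
\end{lem}

\begin{proof}
Select each element of $[0,T)$ independently with probability $(\log\nu)/\nu$, and let $G_0$ be the resulting set. If $\Phi\leq t<T$, then $t-\mathcal O\subset[0,T)$, so $t\notin\mathcal O+G_0$ with probability at most $1/\nu$. Let $G$ consist of $G_0$, of these uncovered integers $t$, and of $[0,\Phi)$. It has the covering property since $0\in\mathcal O$. Its expected size is at most $\Phi\log\nu+2\Phi$.
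\end{proof}

\subsection{The main inequality}
The proof below is in the spirit of Laurent's interpolation determinants \cite{La} and of Bost's slope inequalities \cite{Bost}.

\begin{prop}\label{prop:crit}
Let $v$ be a place of $K$ and let $\omega\in K$ satisfy $0<|\omega|_v\leq1/4$. Let $\varphi_1,\ldots,\varphi_n$ be power series in $w$ with non-negative integer coefficients, and let $I$ be a subspace of $K^n$. Let $\nu$ and $\Phi$ be positive integers, $T:=\nu\Phi$, and $R\geq1$. Assume the following.
\begin{itemize}
\item[{\rm (i)}] For every $t\geq0$, the sum of the coefficients of $w^0,\ldots,w^t$ in $\varphi_1+\cdots+\varphi_n$ is at most $2^{\max(0,t-T)}R$.
\item[{\rm (ii)}] There is a set $\mathcal O\subset[0,\Phi)$ of $\nu$ integers, containing $0$, each of which is the order of vanishing of a series $\sum a_i\varphi_i$ with $(a_i)\in I$.
\item[{\rm (iii)}] There is $\theta\in K_v^n$ such that $\sum a_i\theta_i=0$ for all $(a_i)\in I$, and
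$$
\Vert\theta-(\varphi_1(\omega),\ldots,\varphi_n(\omega))\Vert_v\leq R\,|\omega|_v^T\,.
$$
\end{itemize}
Then
\begin{equation}\label{eq:crit}
\delta_v\log\frac1{|\omega|_v}\leq2\log(4R)+\frac{2+\log\nu}{\nu}\,h(I)\,.
\end{equation}
\end{prop}

\begin{proof}
Let $G$ be given by Lemma~\ref{lem:cover}. For $a=(a_{b,i})\in(K^n)^G$, let $\tau_t(a)$ be the coefficient of $w^t$ in
\begin{equation}\label{eq:aux}
\sum_{b\in G}w^b\sum_{i=1}^na_{b,i}\,\varphi_i(w)\,.
\end{equation}
The coordinates of the linear form $\tau_t$ are the coefficients of $w^{t-b}$ in the $\varphi_i$. Hence its norm is at most $1$ at finite places and, by (i), at most $2^{\max(0,t-T)}R$ at archimedean places.

By (ii) and the choice of $G$, every $t<T$ is the order of a series \eqref{eq:aux} with $a\in I^G$. The restrictions of $\tau_0,\ldots,\tau_{T-1}$ to $I^G$ are therefore linearly independent. Let $\Omega'$ be the exterior product of a basis of $(I^G)^\perp$. Then $h(\Omega')=|G|\,h(I)$ and
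$$
\Omega:=\tau_0\wedge\cdots\wedge\tau_{T-1}\wedge\Omega'\neq0\,.
$$

We now work over $K_v$. The form $\theta'$ with coordinates $\omega^b\theta_i$ vanishes on $I^G$. Thus $\Omega$ does not change if we replace $\tau_0$ with
$$
\tau':=\sum_{t<T}\omega^t\tau_t-\theta'\,.
$$
The form $\sum_{t\geq0}\omega^t\tau_t$ has coordinates $\omega^b\varphi_i(\omega)$. Using (iii), we get
$$
\Vert\tau'\Vert_v\leq R|\omega|_v^T\sum_{b\in G}|\omega|_v^b+R\sum_{t\geq T}2^{t-T}|\omega|_v^t\leq4R\,|\omega|_v^T\,.
$$
We bound $\Omega$ using $\tau'$ at the place $v$ and $\tau_0$ at the other places. This yields
$$
0\leq h(\Omega)\leq\delta_v\log\big(4R|\omega|_v^T\big)+T\log R+|G|\,h(I)\,.
$$
Dividing by $T$ gives \eqref{eq:crit}.
\end{proof}

\section{Splitting the series along residue classes}\label{sec:split}

In this section, $f_1,\ldots,f_m$ satisfy the assumptions of Theorem~\ref{thm:main}, and $K$ is a number field containing their coefficients. We may assume that $\eta\leq1$. We write $s:=|S|$ and $\U:=\U_S$, and we let $\ba(n)\in K^m$ be the vector of the coefficients of $z^n$. Implied constants never depend on the modulus $j$ introduced below.

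\subsection{The choice of the modulus}
Let $\lambda(j)$ be the exponent of the group $(\mathbb Z/j\mathbb Z)^\times$. We use the following result of Erd\H os, Pomerance, and Schmutz \cite[Theorem 1]{EPS}, which rests on the work of Adleman, Pomerance, and Rumely \cite{APR}.

\begin{thm}\label{thm:EPS}
There is a constant $c$ such that $\lambda(j)<(\log j)^{c\log\log\log j}$ for infinitely many $j$.
\end{thm}

From now on, $j$ is one of these integers and is as large as we need. A \emph{class} is a non-empty set of the form
$$
C=\{n\in\U\mid n\equiv\rho_C \bmod j,\ \ba(n)=\bb_C\}\,,
$$
where $0\leq\rho_C<j$ and $\bb_C\neq0$. The powers of a given prime take at most $\lambda(j)+\log_2j$ values modulo $j$, and $\ba(n)$ takes finitely many values. We can therefore choose an upper bound $r$ for the number of classes such that
\begin{equation}\label{eq:r}
\log j\leq r\qquad\text{and}\qquad r=j^{o(1)}\,.
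\end{equation}
In particular, $r\to\infty$, and every quantity bounded by $r^{O(1)}$ is $o(j)$. Setting
$$
g_C(w):=\sum_{n\in C}w^{\lfloor n/j\rfloor}\,,
$$
we have
\begin{equation}\label{eq:split}
(f_1(z),\ldots,f_m(z))=\sum_Cz^{\rho_C}g_C(z^j)\,\bb_C\,.
\end{equation}
We fix the parameters
\begin{gather*}
e:=r^3,\qquad N:=3r^5,\qquad \Lambda:=2(N+1)^{r+2},\\
B:=2N\big(2^{37}N^2\big)^{8N^3(s+1)},\qquad H:=8jNB\,.
\end{gather*}
By \eqref{eq:r}, both $\log H$ and $\log\Lambda$ are at most $r^{O(1)}$.

\subsection{Rich and poor classes}
A class may have very few small elements, and its series then behaves like a polynomial. We separate such classes from the others.

\begin{lem}\label{lem:rich}
There are a real number $Y\geq j$, a positive integer $\vartheta$, and a partition of the set of classes into \emph{rich} and \emph{poor} ones, with the following properties.
\begin{itemize}
\item[{\rm (a)}] Each rich class has at least $H\vartheta$ elements in $[1,Y]$.
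\item[{\rm (b)}] The union of the poor classes has fewer than $r\vartheta$ elements in $[1,Y]$, and none in $(Y,\Lambda Y]$.
\item[{\rm (c)}] The vectors $\bb_C$, where $C$ is rich, span $K^m$.
\item[{\rm (d)}] $\log\log(\Lambda Y)\leq r^{O(1)}$.
\end{itemize}
\end{lem}

\begin{proof}
For $0\leq i\leq r+1$, put
$$
\vartheta_i:=H^{r+1-i},\qquad X_i:=\Lambda^{ir\vartheta_0}\exp\big((r\vartheta_0)^{1/\eta}\big)\,,
$$
and let $\mathcal R_i$ be the set of classes with at least $\vartheta_i$ elements in $[1,X_i]$. These $r+2$ sets form a non-decreasing chain, so $\mathcal R_i=\mathcal R_{i+1}$ for some $i\leq r$. We declare the members of $\mathcal R_i$ to be rich, and we put $\vartheta:=\vartheta_{i+1}$.

The poor classes have in total fewer than $r\vartheta\leq r\vartheta_0$ elements in $[1,X_{i+1}]$. Now $(X_i,X_{i+1}]$ is a disjoint union of $r\vartheta_0$ intervals of the form $(Y,\Lambda Y]$, so one of them contains no such element. This choice of $Y$ satisfies (a) and (b), and $Y\geq X_0\geq\exp(r)\geq j$. Property (d) follows from $\Lambda Y\leq X_{r+1}$.

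To prove (c), let $\mu$ be a non-zero linear form on $K^m$. There are only finitely many possibilities for the support of $\sum\mu(\ba(n))z^n$. Hence, for $j$ large independently of $\mu$, this support has at least $(\log X_0)^\eta=r\vartheta_0$ elements in $[1,X_0]$. It is a union of at most $r$ classes, so one of them belongs to $\mathcal R_0\subset\mathcal R_i$. For this rich class $C$, we have $\mu(\bb_C)\neq0$.
\end{proof}

We attach an indeterminate $x_C$ to each rich class and an indeterminate $u_C$ to each poor class. We write $\bx=(x_C)$, $\bu=(u_C)$, and $\bg=(g_C)_{C\text{ rich}}$. For a poor class $C$, put
$$
p_C(w):=\sum_{n\in C,\ n\leq Y}w^{\lfloor n/j\rfloor}\,.
$$
Let $V_t$ be the space of polynomials in $K[w,\bu]$ of total degree at most $t$. Let $U_t\subset K[w]$ be its image under the substitution $u_C\mapsto p_C(w)$, and put $d(t):=\dim U_t$.

\begin{lem}\label{lem:k}
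There is an integer $k\geq1$ such that $k+e\leq N$,
$$
d(k+e)\leq2d(k-1),\quad\text{and}\quad e\,\big(d(k+e)-d(k+e-1)\big)\leq2d(k-1)\,.
$$
\end{lem}

\begin{proof}
The function $d$ is non-decreasing and $1\leq d(t)\leq(t+1)^{r+1}$. Since $2^{r^2}>(2r^2e+1)^{r+1}$ for large $r$, there is $a\in\{0,2e,\ldots,2(r^2-1)e\}$ with $d(a+2e)\leq2d(a)$. Choose $k\in(a,a+e]$ for which $d(k+e)-d(k+e-1)$ is minimal. This difference is at most $d(a+2e)/e$, and $d(a)\leq d(k-1)$.
\end{proof}

\subsection{A zero estimate}
By an \emph{$S$-unit}, we mean a rational number $\pm\prod_{p\in S}p^{a_p}$ with $a_p\in\mathbb Z$. A solution of
\begin{equation}\label{eq:unit}
y_1+\cdots+y_h=b\qquad(b\in\mathbb Q,\ b\neq0)
\end{equation}
is \emph{non-degenerate} if no non-empty subsum of the left-hand side vanishes. We need the following case of \cite[Theorem 3]{Ev}.

\begin{thm}[Evertse]\label{thm:Ev}
Equation \eqref{eq:unit} has at most $(2^{35}h^2)^{h^3(s+1)}$ non-degenerate solutions in $S$-units.
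\end{thm}

Let $\mathcal E(b)$ be the set of first coordinates of the non-degenerate solutions of \eqref{eq:unit} in $S$-units, for all $h\leq2N$. By Theorem~\ref{thm:Ev}, it has at most $B$ elements.

\begin{lem}\label{lem:zero}
Let $Q_\beta\in U_{k-1}$, $|\beta|\leq e$, be polynomials that are not all zero, indexed by the exponents of the monomials in $\bx$. Then the series
$$
\Psi(w):=\sum_{|\beta|\leq e}Q_\beta(w)\,\bg(w)^\beta
$$
is non-zero, and its order of vanishing is at most $NY/j$.
\end{lem}

\begin{proof}
Choose $\beta$ with $Q_\beta\neq0$ and $l:=|\beta|$ maximal, and choose $t$ such that $w^t$ has a non-zero coefficient in $Q_\beta$. Call \emph{poor integers} the elements of the poor classes that are at most $Y$.

We choose successively integers $n_1,\ldots,n_l\leq Y$, taking $\beta_C$ of them in each rich class $C$. We require that $n_a\notin\mathcal E(b)$ whenever $b$ is one of the following:
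\begin{itemize}
\item a non-zero integer with $|b|\leq2jN$;
\item a poor integer or the negative of one;
\item one of $-n_1,\ldots,-n_{a-1}$.
\end{itemize}
At each step, this excludes at most $B(4jN+2r\vartheta+N)<H\vartheta$ values. The choice is thus possible by Lemma~\ref{lem:rich}(a). Put
$$
t^*:=t+\lfloor n_1/j\rfloor+\cdots+\lfloor n_l/j\rfloor\,.
$$
Since $Y\geq j$, we have $t\leq kY/j$, and so $t^*\leq NY/j$. We show that $w^{t^*}$ has a non-zero coefficient in $\Psi$.

Each contribution to this coefficient comes from an equality
$$
t^*=t'+\lfloor n'_1/j\rfloor+\cdots+\lfloor n'_{l'}/j\rfloor\,,
$$
where $l'\leq l$, the $n'_a$ belong to rich classes, and $w^{t'}$ occurs in some $Q_{\beta'}$. By the definition of $U_{k-1}$, each of $jt$ and $jt'$ is the sum of at most $k$ poor integers and of an integer of absolute value at most $jk$. Multiplying by $j$, we obtain a relation
\begin{equation}\label{eq:rel}
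n_1+\cdots+n_l-n'_1-\cdots-n'_{l'}+\sum\pm\,n''+b=0\,.
\end{equation}
Here the $n''$ are at most $2k$ poor integers, and $|b|\leq2jk+je\leq2jN$. We omit the term $b$ if it is zero. The other terms are $S$-units, and there are at most $2N$ of them.

Partition \eqref{eq:rel} into minimal vanishing subsums, and consider the subsum that contains a given $n_a$. It cannot contain $b$, for otherwise $n_a\in\mathcal E(-b)$. So all its terms are $S$-units. It cannot contain a term $\pm n''$, for otherwise $n_a\in\mathcal E(\mp n'')$. It cannot contain two of the terms $n_1,\ldots,n_l$, for then the one chosen later would belong to $\mathcal E(-n_{a'})$, where $n_{a'}$ is the other. Hence this subsum consists of $n_a$ and of at least one of the terms $-n'_1,\ldots,-n'_{l'}$.

As $l'\leq l$, it follows that $l'=l$ and that $(n'_1,\ldots,n'_l)$ is a rearrangement of $(n_1,\ldots,n_l)$. Thus $\beta'=\beta$ and $t'=t$. The coefficient of $w^{t^*}$ in $\Psi$ is therefore a positive integer multiple of the coefficient of $w^t$ in $Q_\beta$.
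\end{proof}

\section{Proofs of Theorems \ref{thm:trans} and \ref{thm:main}}\label{sec:proof}

We now have all the tools for our main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\bxi:=(f_1(\alpha),\ldots,f_m(\alpha))$. Assume that $P(\bxi)=0$ for some non-zero $P\in\Qb[y_1,\ldots,y_m]$, of total degree $D\geq1$. An invertible linear change of $f_1,\ldots,f_m$ preserves the assumptions, so we may assume that the coefficient of $y_1^D$ in $P$ is $1$. Let $K$ be a number field containing $\alpha$ and the coefficients of $P$ and of the $f_i$. Let $v$ be the place induced by $K\subset\bC$.

We use the notation of Section~\ref{sec:split}. Implied constants may depend on all the data just fixed, but not on $j$. Put $\omega:=\alpha^j$, so that $|\omega|_v\leq1/4$ for large $j$. Let $r_1$ be the number of rich classes, and put
$$
\Delta:=\binom{e+r_1}{r_1},\qquad\nu:=\Delta\,d(k-1),\qquad\Phi:=\lfloor NY/j\rfloor+1,\qquad T:=\nu\Phi\,.
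$$
We have $e<\nu\leq(N+1)^{r+1}$ and $NY<j\Phi\leq(N+1)Y$. Hence
\begin{equation}\label{eq:T}
T\geq2sN\qquad\text{and}\qquad Y\leq j(T+1)\leq\Lambda Y\,.
\end{equation}

Let $K[\bx]_{\leq e}$ be the space of polynomials in $\bx$ of degree at most $e$, and put
$$
W:=K[\bx]_{\leq e}\otimes V_k\subset K[\bx,w,\bu]\,.
$$
Its dimension $n$ is at most $(N+1)^{r+1}$. Let $\varphi_1,\ldots,\varphi_n$ be the series obtained from its monomials by the substitutions $x_C\mapsto g_C(w)$ and $u_C\mapsto p_C(w)$. We shall apply Proposition~\ref{prop:crit} to these series and to a suitable subspace $I$ of $W$.

\medskip
\noindent\emph{Step 1: the size of the coefficients.}
Put
$$
\kappa(t):=\big(3+\log_2(j(t+1))\big)^s,\qquad R:=(4\kappa(T))^N\,.
$$
The set $\U$ has at most $\kappa(t)-2$ elements that are at most $j(t+1)$. The series $\varphi_1+\cdots+\varphi_n$ is bounded coefficientwise by $(1+w+\sum_Cg_C)^N$. The sum of its coefficients up to the order $t$ is thus at most $\kappa(t)^N$. For $t\geq T$, we have
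$$
\big(\kappa(t+1)/\kappa(t)\big)^N\leq\exp\big(sN/(t+1)\big)\leq2\,.
$$
Hence Condition (i) of Proposition~\ref{prop:crit} holds. By \eqref{eq:T} and Lemma~\ref{lem:rich}(d),
\begin{equation}\label{eq:R}
\log R\leq r^{O(1)}=o(j)\,.
\end{equation}

\medskip
\noindent\emph{Step 2: the subspace $I$.}
By Lemma~\ref{lem:rich}(c), there are rich classes $C_1,\ldots,C_m$ such that $\bb_{C_1},\ldots,\bb_{C_m}$ is a basis of $K^m$. Let $\bx'$ be the family of the $r_1-m$ other variables $x_C$. The system
\begin{equation}\label{eq:y}
\by=\sum_{C\text{ rich}}\alpha^{\rho_C}x_C\,\bb_C+\sum_{C\text{ poor}}\alpha^{\rho_C}u_C\,\bb_C
\end{equation}
expresses $x_{C_1},\ldots,x_{C_m}$ as linear forms in $\by=(y_1,\ldots,y_m)$, $\bx'$, and $\bu$. We substitute these forms into an element of $W$, and then take the remainder of the division by $P$ with respect to $y_1$. This defines a linear map
$$
\sigma:W\longrightarrow Z\otimes V_{k+e}\,,
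$$
where $Z$ is the space of polynomials in $(\by,\bx')$ of total degree at most $e$ and of degree less than $D$ in $y_1$. We have
\begin{equation}\label{eq:Z}
\dim Z\leq D\binom{e+r_1-1}{r_1-1}=\frac{D\,r_1\,\Delta}{e+r_1}\leq\frac{D\Delta}{r^2}\,.
\end{equation}
Let $L$ be the kernel of the substitution $V_{k+e}\to U_{k+e}$, and put
$$
J:=L+(w-\omega)V_{k+e-1},\qquad I:=\sigma^{-1}(Z\otimes J)\,.
$$

\medskip
\noindent\emph{Step 3: orders of vanishing.}
The two operations defining $\sigma$ are $K[w,\bu]$-linear. Hence $I$ contains $K[\bx]_{\leq e}\otimes(w-\omega)V_{k-1}$. The corresponding series are the $(w-\omega)\Psi(w)$, with $\Psi$ as in Lemma~\ref{lem:zero}. By that lemma, they form a space of dimension $\nu$ whose non-zero elements have order less than $\Phi$. Such a space has exactly $\nu$ distinct orders, and $0$ is the order of $w-\omega$. This gives Condition (ii).

\medskip
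\noindent\emph{Step 4: a point at which $I$ vanishes.}
By \eqref{eq:split}, the right-hand side of \eqref{eq:y} takes the value $\bxi$ when every variable $x_C$ or $u_C$ is replaced with $g_C(\omega)$. If we replace $u_C$ with $p_C(\omega)$ instead, we lose the terms $\ba(n)\alpha^n$ with $n>Y$ in a poor class. By Lemma~\ref{lem:rich}(b), their sum has norm $O(|\alpha|_v^{\Lambda Y})$. We express this sum in the basis $\alpha^{\rho_{C_i}}\bb_{C_i}$, $1\leq i\leq m$, and add its coordinates to the numbers $g_{C_i}(\omega)$. There are finitely many possibilities for the $\bb_{C_i}$. So, using \eqref{eq:T}, we obtain numbers $\gamma_C\in K_v$, for $C$ rich, such that
$$
|\gamma_C-g_C(\omega)|_v\ll|\alpha|_v^{\Lambda Y-j}\leq|\omega|_v^T\,,
$$
and such that \eqref{eq:y} gives exactly $\by=\bxi$ at the point
$$
x_C=\gamma_C,\qquad w=\omega,\qquad u_C=p_C(\omega)\,.
$$
Since $P(\bxi)=0$, an element of $W$ and its image under $\sigma$ take the same value at this point. The elements of $J$ vanish there, and so do the elements of $I$.

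Let $\theta$ be the vector of the values of the monomials of $W$ at this point. All the numbers $\gamma_C$, $g_C(\omega)$, $p_C(\omega)$, and $\omega$ have absolute value at most $2$. Therefore
$$
\Vert\theta-(\varphi_1(\omega),\ldots,\varphi_n(\omega))\Vert_v\ll(N+1)^{r+2}\,2^N|\omega|_v^T\,.
$$
As $(N+1)^{r+2}=o(2^N)$ and $R\geq4^N$, Condition (iii) holds for large $j$.

\medskip
\noindent\emph{Step 5: the height of $I$.}
We first consider $J$. The space $L^\perp$ has a basis made of $d(k+e)$ linear forms, each of which extracts one coefficient after the substitution $u_C\mapsto p_C$. Their coordinates are non-negative integers. By \eqref{eq:T}, the sum of these coordinates is at most $\kappa(T)^N\leq R$ for each form. Thus $h(L)\leq d(k+e)\log R$.

Next, $J/L$ is isomorphic to $(w-\omega)U_{k+e-1}$. A basis of $J$ is therefore obtained from a basis of $L$ by adding $d(k+e-1)$ products of $w-\omega$ by a monomial. Each of them has height at most $jh(\alpha)+1$. Let $q:=d(k+e)-d(k+e-1)$ be the codimension of $J$ in $V_{k+e}$. By \eqref{eq:R} and Lemma~\ref{lem:k},
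\begin{equation}\label{eq:J}
h(J)\ll j\,d(k-1)\qquad\text{and}\qquad eq\leq2d(k-1)\,.
\end{equation}

We now consider $\sigma$. The linear forms of Step 2 have at most $r$ terms. Each coefficient is the product of an element of a finite set, independent of $j$, by a power $\alpha^\rho$ with $|\rho|<j$. To compute the image of a monomial, we multiply at most $e$ of these forms, and then replace $y_1^D$ with $y_1^D-P$ in at most $e$ successive rounds. At a place $v'$, we thus get
$$
\Vert\sigma\Vert_{v'}\leq\Big(c_{v'}\max\big(|\alpha|_{v'},|\alpha|_{v'}^{-1}\big)^j\Big)^e\,,
$$
with an additional factor $n\,r^e$ if $v'$ is archimedean. Here $c_{v'}\geq1$ does not depend on $j$, and equals $1$ for almost all $v'$. It follows that
\begin{equation}\label{eq:sigma}
h^+(\sigma)\ll ej\,.
\end{equation}

The space $I^\perp$ is the image of $(Z\otimes J)^\perp$ under the transpose of $\sigma$. The latter space is the direct sum of $\dim Z$ copies of $J^\perp$. Combining Lemma~\ref{lem:image} with \eqref{eq:Z}, \eqref{eq:J}, and \eqref{eq:sigma}, we obtain
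\begin{equation}\label{eq:I}
h(I)\leq\big(h(J)+q\,h^+(\sigma)\big)\dim Z\ll\frac{j\,d(k-1)\,\Delta}{r^2}=\frac{j\nu}{r^2}\,.
\end{equation}

\medskip
\noindent\emph{Step 6: conclusion.}
We have $\log\nu\ll r\log r$. Proposition~\ref{prop:crit}, together with \eqref{eq:R} and \eqref{eq:I}, gives
$$
j\,\delta_v\log\frac1{|\alpha|_v}\leq r^{O(1)}+O\Big(\frac{j\log r}{r}\Big)\,.
$$
By \eqref{eq:r}, the right-hand side is $o(j)$ as $j$ tends to infinity along the integers of Theorem~\ref{thm:EPS}. This contradicts $|\alpha|_v<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Write $f(z)=\sum_{i\geq1}a_iz^{n_i}$, with $a_i\neq0$ and $n_1<n_2<\cdots$. If the ratios $n_{i+1}/n_i$ are bounded, then $f$ has $\gg\log X$ non-zero coefficients of index at most $X$. Theorem~\ref{thm:main} then applies with $m=1$.

Suppose now that these ratios are unbounded and that $f(\alpha)$ is algebraic. Put $\varepsilon_i:=f(\alpha)-\sum_{t\leq i}a_t\alpha^{n_t}$. These numbers lie in a fixed number field, and $h(\varepsilon_i)\ll n_i$. Theorem~\ref{thm:Ev} with $h=2$ shows that $n_{i+1}-n_i\to\infty$. Hence $\varepsilon_i=(a_{i+1}+o(1))\alpha^{n_{i+1}}$. For large $i$, the number $\varepsilon_i$ is thus non-zero, and Liouville's inequality gives $n_{i+1}\ll n_i$, a contradiction.
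\end{proof}

\section{Applications to smooth numbers and to $\beta$-expansions}\label{sec:app}

We first restate Theorem~\ref{thm:main} so as to allow linear relations between the series.

\begin{coro}\label{coro:lin}
Let $f_1,\ldots,f_m$ be $S$-series, and let $\alpha\in\Qb$ with $0<|\alpha|<1$. Assume that each $\Qb$-linear combination of the $f_i$ either is a polynomial or has $\gg\log X$ non-zero coefficients of index at most $X$. Then the ideal of algebraic relations between $f_1(\alpha),\ldots,f_m(\alpha)$ is generated by the polynomials
$$
\mu_1y_1+\cdots+\mu_my_m-Q(\alpha)\,,
$$
where $\mu_i\in\Qb$ and $Q\in\Qb[z]$ satisfy $\mu_1f_1+\cdots+\mu_mf_m=Q$.
\end{coro}

\begin{proof}
After an invertible linear change, we may assume that $f_1,\ldots,f_t$ are linearly independent modulo polynomials and that $f_{t+1},\ldots,f_m$ are polynomials. By Theorem~\ref{thm:main}, the numbers $f_1(\alpha),\ldots,f_t(\alpha)$ are algebraically independent. The ideal is thus generated by the $y_i-f_i(\alpha)$ with $i>t$.
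\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
(i) Let $S_1,\ldots,S_m$ be distinct, and let $S$ be their union. Consider a non-trivial combination $\sum\mu_iF_{S_i}$. Among the sets $S_i$ with $\mu_i\neq0$, choose one that is maximal for inclusion, and let $b$ be the product of its elements. For every $t\geq1$, the coefficient of $z^{b^t}$ in the combination is $\mu_i$. Hence Theorem~\ref{thm:main} applies.

(ii) The group generated by the $\alpha_i$ has rank one. We can thus write $\alpha_i=\zeta_i\alpha^{k_i}$, where $\zeta_i$ is a root of unity, $k_i\geq1$, and $0<|\alpha|<1$. The series $f_i(z):=F_{S_i}(\zeta_iz^{k_i})$ are $S$-series for a suitable $S$.

There are positive integers $a$ and $t$ such that, for all $p\in S$ and all $n\in\U_S$ divisible by $p^a$, the coefficients of $z^n$ and of $z^{np^t}$ in each $f_i$ are equal. Indeed, the condition $n/k_i\in\U_{S_i}$ does not change under $n\mapsto np^t$ when $a$ is large, and the powers of $p$ are eventually periodic modulo the order of $\zeta_i$. If a linear combination of the $f_i$ is not a polynomial, its support contains some $n$ divisible by some $p^a$. It then contains the geometric progression $n,np^t,np^{2t},\ldots$ Corollary~\ref{coro:lin} now gives the result.
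\end{proof}

In a given case, the linear relations are easy to list. We do this for the series $F=F_{\{2,3\}}$ of Section~\ref{sec:gap}, which satisfies
\begin{equation}\label{eq:six}
F(z^6)=z-F(z)+F(z^2)+F(z^3)\,.
\end{equation}

\begin{prop}
Let $\alpha\in\Qb$ with $0<|\alpha|<1$. The numbers $F(\alpha^k)$, where $k\geq1$ is not divisible by $6$, are algebraically independent over $\Qb$. They generate over $\Qb$ the same ring as all the numbers $F(\alpha^k)$, $k\geq1$.
\end{prop}

\begin{proof}
The second claim follows from \eqref{eq:six} by induction on $k$. For the first, note that the sets $c\,\U_{\{2,3\}}$, with $c$ coprime to $6$, are pairwise disjoint. It is therefore enough to check the assumption of Theorem~\ref{thm:main} for a non-trivial finite combination
$$
\sum_{a\geq0}\mu_aF(z^{c2^a})+\sum_{b\geq1}\mu'_bF(z^{c3^b})\,.
$$
If $\mu_a\neq0$ for some $a\geq1$, then for every $t\geq 0$ the coefficients of index $c2^a3^t$ and $c2^{a-1}3^t$ differ by $\mu_a$, so one of them is non-zero. The case where some $\mu'_b$ is non-zero is symmetric. In the remaining case, the combination is $\mu_0F(z^c)$ with $\mu_0\neq0$. In all cases, there are $\gg\log X$ non-zero coefficients of index at most $X$.
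\end{proof}

Our last application is Theorem~\ref{thm:trans} at the point $1/\beta$. For Pisot and Salem bases, it follows from \cite{Ka16}.

\begin{coro}
Let $\beta>1$ be any real algebraic number, and let $\sum_{n\geq1}t_n\beta^{-n}$ be the $\beta$-expansion of an algebraic number in $(0,1)$. If this expansion is infinite, then the greatest prime factor of $n$ is unbounded on the set of $n$ with $t_n\neq0$.
\end{coro}

\begin{rem}
Our method has two limitations. It does not give algebraic independence at multiplicatively independent points, because Proposition~\ref{prop:crit} concerns series in one variable. It also needs the exponents to occupy at most a small power of $j$ residue classes modulo $j$. This excludes series such as $\sum z^{n^3}$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ABS} B. Adamczewski, J. Bell, and D. Smertnig, \emph{A height gap theorem for coefficients of Mahler functions}, J. Eur. Math. Soc. \textbf{25} (2023), 2525--2571.

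\bibitem{AF} B. Adamczewski and C. Faverjon, \emph{Mahler's method in several variables and finite automata}, arXiv:2012.08283.

\bibitem{APR} L. M. Adleman, C. Pomerance, and R. S. Rumely, \emph{On distinguishing prime numbers from composite numbers}, Ann. of Math. \textbf{117} (1983), 173--206.

\bibitem{BBCP} D. H. Bailey, J. M. Borwein, R. E. Crandall, and C. Pomerance, \emph{On the binary expansions of algebraic numbers}, J. Th\'eor. Nombres Bordeaux \textbf{16} (2004), 487--518.

\bibitem{Bo} E. Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, Vol. 2, Academic Press, 1981, 1--67.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{Bost} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{93} (2001), 161--221.

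\bibitem{Co} A. Cobham, \emph{Uniform tag sequences}, Math. Systems Theory \textbf{6} (1972), 164--192.

\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Some new applications of the Subspace Theorem}, Compositio Math. \textbf{131} (2002), 319--340.

\bibitem{EPS} P. Erd\H os, C. Pomerance, and E. Schmutz, \emph{Carmichael's lambda function}, Acta Arith. \textbf{58} (1991), 363--385.

\bibitem{Ev} J.-H. Evertse, \emph{The number of solutions of decomposable form equations}, Invent. Math. \textbf{122} (1995), 559--601.

\bibitem{Ka16} H. Kaneko, \emph{On the number of nonzero digits in the beta-expansions of algebraic numbers}, Rend. Semin. Mat. Univ. Padova \textbf{136} (2016), 205--223.

\bibitem{Ka17} H. Kaneko, \emph{Arithmetical properties of real numbers related to beta-expansions}, arXiv:1708.03093.

\bibitem{KOT} H. Kaneko, S. Oshima, and T. Tsurumaki, \emph{An extension of algebraic independence of special values for non-lacunary power series}, arXiv:2609.15590.

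\bibitem{La} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Lo} G. G. Lorentz, \emph{On a problem of additive number theory}, Proc. Amer. Math. Soc. \textbf{5} (1954), 838--841.

\bibitem{Ma29} K. Mahler, \emph{Arithmetische Eigenschaften der L\"osungen einer Klasse von Funktionalgleichungen}, Math. Ann. \textbf{101} (1929), 342--366.

\bibitem{Ma65} K. Mahler, \emph{Arithmetic properties of lacunary power series with integral coefficients}, J. Austral. Math. Soc. \textbf{5} (1965), 56--64.

\bibitem{Ni} Ku. Nishioka, \emph{Algebraic independence by Mahler's method and $S$-unit equations}, Compositio Math. \textbf{92} (1994), 87--110.

\bibitem{Si} C. L. Siegel, \emph{\"Uber einige Anwendungen diophantischer Approximationen}, Abh. Preuss. Akad. Wiss., Phys.-Math. Kl. (1929), no. 1.

\end{thebibliography}

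\end{document}
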